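\documentclass[conference]{IEEEtran}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\X}{\mathcal{X}}

\begin{document}
\title{Byzantine Agreement with High Probability: Optimal Round Complexity against a Static Full-Information Adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To understand how much randomized Byzantine agreement depends on secrecy, we study synchronous agreement among $n$ parties when $t<n/3$ of them are corrupted in advance by an adversary who sees every message.
We prove that every protocol with $r\le t/2$ rounds fails with probability at least $\frac18\left(\frac{t}{10n}\right)^{2r}$.
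Together with a matching protocol, this shows that any failure probability $\delta\le 1/n$ takes $\Theta(\min\{t,\log(1/\delta)/\log(n/t)\})$ rounds.
In particular, agreement with high probability against linearly many faults takes $\Theta(\log n)$ rounds, and the classical $r^{-O(r)}$ lower bound on the failure probability is not tight in this model.
We also show that fail-stop faults do allow failure probability $r^{-\Omega(r)}$, so a general compiler from fail-stop to Byzantine faults cannot preserve both the number of rounds and the reliability.
\end{abstract}

\section{Introduction}
Byzantine agreement \cite{PSL} lets $n$ parties reach a common decision although $t$ of them behave arbitrarily, and its round complexity limits the speed of the fault-tolerant systems built on it.
Deterministic protocols need $t+1$ rounds \cite{FL}.
Randomized protocols can stop much earlier at the price of a small probability of failure, and the basic question is how fast this probability can decay with the number of rounds $r$.
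For $t=\Theta(n)$, Karlin and Yao \cite{KY} and Chor, Merritt and Shmoys \cite{CMS} showed that it is at least $(cr)^{-r}$ for a constant $c$.
In this paper we study the question in the \textit{full-information} model, where the parties have neither cryptography nor private channels.
The adversary is \textit{static}, \emph{i.e.}, it selects the corrupt parties before the protocol starts.

\par Earlier work on randomized synchronous agreement falls into three groups, according to the power of the adversary: 1) an adversary from whom secrets can be kept, 2) an adaptive full-information adversary, and 3) a static full-information adversary.
In the first group, a constant expected number of rounds suffices \cite{FM}.
Whether the $(cr)^{-r}$ bound can be matched remained open for a long time.
Following \cite{FLL}, it was matched with a trusted setup in \cite{GGL}, and recently without one in \cite{GKL}.
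In the second group, polynomially many rounds are needed when $t=\Theta(n)$ \cite{BJBO}, and against a strongly adaptive adversary the expected round complexity is now known up to logarithmic factors \cite{DP,Efron}.
Our results belong to the third group.
Here, protocols with $O(\log n)$ rounds were given for $t\le n/(4+\gamma)$ in \cite{BPV} and for $t<n/(3+\gamma)$ in \cite{GPV}, where $\gamma>0$ is any constant.
The bound of \cite{KY,CMS} only shows that failure probability $1/n$ requires $\Omega(\log n/\log\log n)$ rounds.
It was strengthened for one and two rounds in \cite{CHMOS}, and to our knowledge it has not been improved for general $r$.
A geometric lower bound is known for asynchronous systems \cite{ACH}, but it relies on a scheduler that can delay different parties at different times.

\par We show that a static full-information adversary can enforce a geometric lower bound in a synchronous system as well, and that this bound is optimal.
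The next example shows the ability of the adversary on which the proof rests.

\begin{example}\label{ex:toy}
Each of $m$ parties holds a sign $b_i\in\{-1,1\}$.
In every round, party $i$ tosses a fair sign $c_i$ and sends $2b_i+c_i$ to everybody.
It then replaces $b_i$ by the sign of the sum of the values received.
Once all signs are equal they stay equal.
Even when the signs are evenly split, the sum typically has size about $\sqrt m$.
An adversary that only stops parties must therefore sacrifice about $\sqrt m$ of them in each round, or wait for a rare tie.
A Byzantine adversary with a constant fraction of the parties can do better.
After seeing the honest coins, it chooses its own coins so that the sum is nearly zero.
One corrupt party then sends different values to different recipients and splits them again.
Only this party has sent inconsistent messages, and the others can steer the coins again in the next round.
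\end{example}

\par We extend this attack to every protocol.
The difficulty is that a protocol might learn about the corrupt set from the steering, and then hand control to parties that are likely to be honest.
We overcome this by finding a distribution on ties that does not depend on the corrupt set, and that a random coalition can nevertheless imitate.
The paper makes the following contributions:
\begin{itemize}
\item We prove that every protocol with $r\le t/2$ rounds fails with probability at least $(t/n)^{O(r)}$;
\item We give a protocol for all $t<n/3$ whose round complexity matches this bound, up to a constant factor, for every failure probability $\delta\le 1/n$;
\item We separate fail-stop from Byzantine faults. It was asked in \cite{GPV} (see also \cite[Section~1.1]{CHMOS}) whether compilers from the former to the latter extend to arbitrary randomized protocols. We show that any such compiler that preserves reliability must lose a factor $\Omega(\log n)$ in rounds.
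\end{itemize}

\par Section~\ref{sec:setup} describes the model and Section~\ref{sec:main} states the results.
Section~\ref{sec:protocol} presents the protocol.
The attack is developed for a single round in Section~\ref{sec:single} and for many rounds in Section~\ref{sec:multi}.
Section~\ref{sec:failstop} treats fail-stop faults.

\section{Setup}\label{sec:setup}
\subsection{System model}
The parties $[n]=\{1,\ldots,n\}$ communicate in synchronous rounds over authenticated point-to-point channels.
There is no broadcast channel and no shared randomness.
Each party has an input bit and private coins.
In each round it sends a message, possibly empty, to every party including itself.
Messages come from a finite set of arbitrary size, and computation is unrestricted.
After round $r$, each party outputs a bit.

\par The \textit{state} of a party consists of its input and all messages that it has sent and received.
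We describe a protocol by giving, for every state, the distribution of the party's next vector of messages or of its output.
Given the states, different parties draw independently.
A protocol with persistent private coins takes this form when the coins are conditioned on the state.
This does not change its behavior against an adversary that looks only at inputs and messages, as ours will.

\subsection{Adversary model}
A \textit{$t$-adversary} chooses the inputs and a set of at most $t$ corrupt parties before the first round.
The other parties are \textit{honest}.
In each round it sees all messages sent by honest parties, and then chooses the messages of the corrupt parties.
It may be randomized and is computationally unbounded.
This is the static, rushing, full-information adversary of \cite{BPV,GPV}.
Our protocols remain correct if it also sees every coin as soon as it is tossed.
Throughout, $1\le t<n/3$, and so $n\ge4$.

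\par A $t$-adversary is \textit{fail-stop} if each corrupt party follows the protocol, with honest coins, until the adversary stops it.
In the round in which a party is stopped, the adversary decides which of its messages are delivered, after seeing all messages of that round.
The party is silent afterwards.

\subsection{Failure probability and round complexity}
An execution \textit{fails} if two honest parties output different bits, or if all honest parties have the same input and one of them outputs the other bit.
The failure probability of a protocol is the supremum of the probability of this event over all $t$-adversaries.
We write $R(n,t,\delta)$ for the least $r\ge1$ such that some $r$-round protocol has failure probability at most $\delta$.

\section{Main results}\label{sec:main}
We begin with the guarantee of our protocol, and then give the lower bound, which is the main result.

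\begin{theorem}[\textbf{Achievability}]\label{thm:ach}
For every integer $k\ge1$, there is a protocol with at most $3k+2$ rounds whose failure probability is at most
\begin{align}
8n^2\left(\frac tn\right)^{2k/3}. \label{eq:ach}
\end{align}
\end{theorem}

\begin{theorem}[\textbf{Impossibility}]\label{thm:imp}
Let $1\le r\le t/2$. The failure probability of every $r$-round protocol is at least
\begin{align}
\frac18\left(\frac{t}{10n}\right)^{2r}. \label{eq:imp}
\end{align}
\end{theorem}

Theorem~\ref{thm:imp} also applies to protocols that never err but decide at a random time.
By cutting such a protocol off after $r$ rounds, we see that some adversary keeps an honest party undecided for $r$ rounds with probability at least \eqref{eq:imp}.

\begin{corollary}[\textbf{Round complexity}]\label{cor:rounds}
Let $0<\delta\le1/n$ and $L=\log(1/\delta)/\log(n/t)$. Then
\begin{align}
\tfrac19\min\{t,L\}\le R(n,t,\delta)\le 26\min\{t,L\}.
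\end{align}
\end{corollary}
\begin{IEEEproof}
Note that $L\ge1$ and $(t/n)^L=\delta$.
Take $k=\lceil7L\rceil$ in Theorem~\ref{thm:ach}.
Since $8n^2\le n^{7/2}\le\delta^{-7/2}$, the bound \eqref{eq:ach} is at most $\delta^{14/3-7/2}\le\delta$, and $3k+2\le26L$.
Also, $3(t+1)\le6t$ rounds suffice with no error, by Lemma~\ref{lem:king} below with a list of $t+1$ distinct parties.

For the lower bound, let $r=R(n,t,\delta)$.
If $r>t/2$ we are done.
Otherwise, since $n/t>3$, the bound \eqref{eq:imp} is at least $(t/n)^{2+7r}$.
Hence $L\le2+7r\le9r$.
\end{IEEEproof}

\par For $t=\Theta(n)$, failure probability $1/n$ therefore takes $\Theta(\log n)$ rounds.
With secrets, $O(\log n/\log\log n)$ rounds suffice \cite{GGL,GKL}.
Our bounds are optimal up to constant factors in the range $\delta\le1/n$.
They do not determine the round complexity for constant $\delta$, or the optimal expected number of rounds.

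\section{Agreement protocol}\label{sec:protocol}
In this section, we prove Theorem~\ref{thm:ach}.
The protocol runs many deterministic agreements in parallel, one for each of several short lists of parties, and discards the unreliable ones by a random test.
The test is the committee elimination of Russell and Zuckerman \cite{RZ}.
Combining it with an agreement for each committee is the approach of \cite{BPV,GPV}.
Our change is to let the whole network run each agreement, with the listed parties acting only as kings.
A list then needs just one honest member, which removes the slack $\gamma$ in the resilience.

\paragraph*{Ingredients}
The first ingredient is the phase king protocol of Berman, Garay and Perry \cite{BGP}, recalled with its proof in Appendix~\ref{app:king}.

\begin{lemma}\label{lem:king}
For every list $K\in[n]^k$ there is a deterministic protocol $\textsc{King}(K)$ with $3k$ rounds such that:
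(i) if all honest parties start with the same bit, they all return it;
(ii) if $K$ contains an honest party, all honest parties return the same bit.
\end{lemma}

For $k>t$, a list of $t+1$ distinct parties already proves Theorem~\ref{thm:ach}.
So let $k\le t$, and put $M=(n/t)^k$.
We may assume $M>n$, since otherwise \eqref{eq:ach} exceeds $1$.
The second ingredient is proved in Appendix~\ref{app:design}.

\begin{lemma}\label{lem:design}
Let $N=\lceil nM\rceil$.
There are a number $p\le1$ with $p^n\le en/M$, lists $K_1,\ldots,K_N\in[n]^k$, and sets $W_{\ell,i}\subseteq[2n]$ of size $2np$ for $\ell\in[N]$ and $i\in[n]$, such that:
(i) for every set $S$ of at most $t$ parties, at most $4n$ of the lists have all their entries in $S$;
(ii) for every $a\in[2n]^n$ there is an $\ell$ with $a_i\in W_{\ell,i}$ for all $i$.
\end{lemma}

These lists and sets are fixed and public. Algorithm~\ref{alg:protocol} shows the protocol.

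\begin{algorithm}[t]
\caption{\textsc{Agreement -- code of one party}}
\begin{algorithmic}[1]
\STATE (Round 1) Send one uniformly random symbol of $[2n]$ to all parties.
\STATE (Round 2) Report to all parties the symbol received from each party. \textit{Accept} symbol $a$ for party $i$ if at least $n-t$ parties report $a$ for $i$.
\STATE For each $\ell\in[N]$, set $v_\ell=0$ if a symbol outside $W_{\ell,i}$ was accepted for some party $i$, and set $v_\ell=1$ otherwise.
\STATE (Rounds $3$ to $3k+2$) For all $\ell$ in parallel, run $\textsc{King}(K_\ell)$ on $v_\ell$ with result $\hat v_\ell$, and run a second copy on the input bit with result $\hat b_\ell$.
\STATE Output $\hat b_\ell$ for the least $\ell$ with $\hat v_\ell=1$. If there is no such $\ell$, output the input bit.
\end{algorithmic}
\label{alg:protocol}
\end{algorithm}

\paragraph*{Performance analysis}
The first two rounds are the usual echo step (cf. \cite{Dolev}).
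The symbol of an honest party is accepted by all honest parties.
Two sets of $n-t$ parties share more than $t$ parties, and hence an honest one.
So honest parties never accept different symbols for the same party.

\par Call a list \textit{bad} if all its entries are corrupt.
Let $\mathcal G$ be the event that, for each bad list $K_\ell$, some honest party $i$ draws a symbol outside $W_{\ell,i}$.
The corrupt set is fixed before the symbols are drawn, so Lemma~\ref{lem:design}(i) gives
\begin{align}
\Prob(\mathcal G^c)\le4n\,p^{n-t}\le4n\left(\frac{en}{M}\right)^{2/3}\le8n^2M^{-2/3}.
\end{align}
It remains to show that the execution does not fail on $\mathcal G$.

\par For a bad list, all honest parties have $v_\ell=0$, and hence $\hat v_\ell=0$.
For any other list, they agree on both $\hat v_\ell$ and $\hat b_\ell$.
Let $a_i$ be the symbol accepted for party $i$ by some honest party, or an arbitrary symbol if there is none.
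Lemma~\ref{lem:design}(ii) gives an $\ell$ for which all honest parties have $v_\ell=1$, and hence $\hat v_\ell=1$.
Thus all honest parties select the same list in the last step.
This list is not bad, so they output the same bit.
If their inputs were all equal, this bit is the common input by Lemma~\ref{lem:king}(i).
Theorem~\ref{thm:ach} follows.

\section{Attack: a single round}\label{sec:single}
In this section, we isolate the steering step of Example~\ref{ex:toy} for an arbitrary function of independent messages.

\par Let $\mu$ be a product distribution with full support on a finite set $\X=\X_1\times\cdots\times\X_n$, and let $f:\X\to\{-1,1\}$ be non-constant.
The \textit{boundary} $\partial f$ is the set of points at which $f$ can be changed by changing one coordinate.
For $A\subseteq[n]$, let $x_{-A}$ denote the coordinates of $x$ outside $A$.
For a distribution $\nu$ on $\X$, define the ratio of marginals
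\begin{align}
g_A(x)=\frac{\nu(x_{-A})}{\mu(x_{-A})}. \label{eq:gA}
\end{align}
Suppose that $x_{-A}$ is drawn from $\mu$, and that a coalition $A$ then draws $x_A$ from $\nu(\cdot\mid x_{-A})$ whenever this is defined.
A point $x$ in the support of $\nu$ is obtained with probability $\nu(x)/g_A(x)$.
The next lemma provides a single $\nu$ on the boundary for which the loss $g_A$ is small on average over $A$.

\begin{lemma}\label{lem:boundary}
Let $1\le s\le n$ and $\epsilon=s/n$.
There is a distribution $\nu$ supported on $\partial f$ such that, for $x\sim\nu$ and an independent uniformly random set $A$ of size $s$,
\begin{align}
\E\,g_A(x)\le\frac{2}{\epsilon\,\Var_\mu(f)}. \label{eq:boundary}
\end{align}
\end{lemma}
\begin{IEEEproof}
We take $\nu$ to be an equilibrium measure in the sense of classical potential theory, and bound its energy by the Poincar\'e inequality.
Norms, inner products and variances refer to $\mu$.

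For $F:\X\to\mathbb R$, let $D(F)=\sum_i\E\,\Var_i(F)$, where $\Var_i$ is the variance in coordinate $i$ with the other coordinates fixed.
We use the orthogonal (Efron--Stein) decomposition $F=\sum_{T\subseteq[n]}F^{=T}$ \cite[Chapter~8]{OD}, which satisfies
\begin{align}
\E(F\mid x_{-A})&=\sum_{T\cap A=\emptyset}F^{=T}, \label{eq:ES1}\\
D(F)&=\sum_T|T|\,\|F^{=T}\|^2\ge\Var(F). \label{eq:ES2}
\end{align}

We first show that every $F\ge0$ with $F\ge1$ on $\partial f$ satisfies
\begin{align}
\Var(f)\le2\left(\|F\|^2+D(F)\right). \label{eq:capacity}
\end{align}
Let $\tilde F=\min\{F,1\}$ and $G=f\cdot(1-\tilde F)$.
Consider a line in direction $i$, \emph{i.e.}, fix all the other coordinates.
If $f$ is constant on the line, then $\Var_i(G)=\Var_i(\tilde F)\le\Var_i(F)$ there.
Otherwise the whole line lies in $\partial f$, and $G$ vanishes on it.
Hence $\Var(G)\le D(G)\le D(F)$.
Since $f=G+f\tilde F$, we have $\Var(f)\le2\Var(G)+2\|\tilde F\|^2$, which gives \eqref{eq:capacity}.

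Next, define the self-adjoint operator $Q$ by $QF=\E_A\,\E(F\mid x_{-A})$.
By \eqref{eq:ES1}, it multiplies $F^{=T}$ by
\begin{align}
\alpha_T=\Prob(A\cap T=\emptyset)\le(1-\epsilon)^{|T|}.
\end{align}
Consequently,
\begin{align}
(1+|T|)\,\alpha_T\le\sum_{l=0}^{|T|}(1-\epsilon)^l\le\frac1\epsilon. \label{eq:alpha}
\end{align}
If $g=\nu/\mu$ is the density of $\nu$, then $g_A=\E(g\mid x_{-A})$.
The left side of \eqref{eq:boundary} is therefore $\langle g,Qg\rangle$.
Choose $\nu$ to minimize this quantity over the compact set of distributions on $\partial f$, and call the minimum $m$.
The term $T=\emptyset$ shows that $m\ge1$.

Moving $\nu$ towards the point mass at any $x\in\partial f$ changes $\langle g,Qg\rangle$ at rate $2(Qg(x)-m)$.
By minimality, this rate is nonnegative.
So $F=Qg/m$ is nonnegative and is at least $1$ on $\partial f$. We obtain
\begin{align}
\Var(f)&\stackrel{(a)}\le\frac{2}{m^2}\sum_T(1+|T|)\,\alpha_T^2\,\|g^{=T}\|^2\nonumber\\
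&\stackrel{(b)}\le\frac{2}{\epsilon m^2}\sum_T\alpha_T\|g^{=T}\|^2=\frac{2}{\epsilon m},
\end{align}
where (a) uses \eqref{eq:capacity} and \eqref{eq:ES2}, and (b) uses \eqref{eq:alpha}.
This is \eqref{eq:boundary}.
\end{IEEEproof}

\section{Attack: multiple rounds}\label{sec:multi}
In this section, we prove Theorem~\ref{thm:imp}.
We first define a random \textit{target sequence} of rounds, along which the decision stays in doubt.
Its distribution does not involve the corrupt set.
We then bound from below the probability that an adversary with a random corrupt set makes the real execution follow such a sequence.
Passing the doubt on through a faulty party in each round goes back to \cite{FL,KY,CMS}, and a random split of the recipients is also used in \cite{CHMOS}.

\paragraph*{Additional notation}
Fix an $r$-round protocol with $1\le r\le t/2$.
Let $s=\lfloor t/2\rfloor$ and $\epsilon=s/n$, so that $r\le s$ and $\epsilon\ge t/(3n)$.
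A \textit{configuration} is a vector of $n$ states, one for each party, after the same round.
A \textit{mixed configuration} is a product distribution on configurations.

\par For a configuration $y$ after round $j$, let $\varphi_j(y)$ be the probability that more than $n/2$ parties output $1$ when all $n$ parties follow the protocol from $y$ onwards.
For a mixed configuration $\pi$, let $\varphi_j(\pi)=\E_{y\sim\pi}\,\varphi_j(y)$.
Put $\psi(u)=\min\{u,1-u\}$.

\par A round is described by a vector $x=(x_1,\ldots,x_n)$, where $x_i$ consists of the state of party $i$ before the round and the messages it sends.
The resulting configuration is denoted by $\Gamma(x)$.
Its entry $\Gamma(x)_l$ depends only on $x_l$ and on the messages addressed to $l$.

\paragraph*{Target sequence}
We may assume that the failure probability is less than $1/2$.
Then $\varphi_0<1/2$ when all inputs are $0$, and $\varphi_0>1/2$ when all inputs are $1$.
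By continuity, independent inputs with a suitable common bias form a mixed configuration $\pi_0$ with $\varphi_0(\pi_0)=1/2$.

\par We now generate $x^1,\pi_1,\ldots,x^r,\pi_r$.
Each mixed configuration $\pi_j$ will be a function of $x^1,\ldots,x^j$, and $\psi_j=\psi(\varphi_j(\pi_j))$ will be positive.
Given $\pi_{j-1}$, let $\mu_j$ be the distribution of the vector $x$ describing round $j$ when the states are drawn from $\pi_{j-1}$ and all parties follow the protocol.
This is a product distribution, which we restrict to its support.
Let
\begin{align}
h(x)=\varphi_j(\Gamma(x)),\qquad q=\mu_j(h>1/2).
\end{align}
Under $\mu_j$, the mean of $h$ is $\varphi_{j-1}(\pi_{j-1})$.
Pointwise, we have $h\le\psi(h)+\mathbf 1\{h>1/2\}$ and $1-h\le\psi(h)+\mathbf 1\{h\le1/2\}$.
Taking expectations gives
\begin{align}
\psi_{j-1}\le\E_{\mu_j}\psi(h)+\psi(q). \label{eq:dichotomy}
\end{align}
We draw $x^j$ from a distribution $\nu_j$ that is chosen in one of two ways.

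\par Round $j$ is \textit{quiet} if $\E_{\mu_j}\psi(h)\ge\psi_{j-1}/2$. In this case, let
\begin{align}
\nu_j(x)=\frac{\mu_j(x)\,\psi(h(x))}{\E_{\mu_j}\psi(h)}, \label{eq:quiet}
\end{align}
and let $\pi_j$ be the point mass at $\Gamma(x^j)$.
Then $\psi_j=\psi(h(x^j))>0$.

\par Otherwise, round $j$ is \textit{split}.
Let $f=1$ where $h>1/2$, and $f=-1$ elsewhere. By \eqref{eq:dichotomy},
\begin{align}
\Var_{\mu_j}(f)=4q(1-q)\ge2\psi(q)\ge\psi_{j-1}>0. \label{eq:var}
\end{align}
Let $\nu_j$ be the distribution given by Lemma~\ref{lem:boundary}.
Since $x^j\in\partial f$, we can select, by a fixed rule, a point $\bar x^j$ that differs from $x^j$ in one coordinate and has the opposite value of $f$.
We call this coordinate the \textit{pivot} of round $j$.
Give each party $l$, independently, the state $\Gamma(\bar x^j)_l$ with probability $\lambda$ and the state $\Gamma(x^j)_l$ otherwise.
As $\lambda$ goes from $0$ to $1$, the value of $\varphi_j$ at this mixed configuration moves continuously from $h(x^j)$ to $h(\bar x^j)$.
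Let $\lambda_j$ be the least $\lambda$ at which it equals $1/2$, and let $\pi_j$ be the corresponding mixed configuration.
Then $\psi_j=1/2$.

\paragraph*{Attack algorithm}
Algorithm~\ref{alg:attack} shows the adversary.
It keeps a simulated state for each corrupt party, which it may overwrite freely.
It knows the states of the honest parties, since it chose the inputs and sees all messages.
The set $A$ does the steering in every split round, and the set $B$ is a guess that should contain all the pivots.
After giving up, the adversary behaves arbitrarily.

\begin{algorithm}[t]
\caption{\textsc{Static attack}}
\begin{algorithmic}[1]
\STATE Choose independent uniformly random sets $A,B\subseteq[n]$ of size $s$. Corrupt $A\cup B$. Draw the inputs from $\pi_0$.
\FOR{$j=1,\ldots,r$}
\STATE Observe the honest messages. Draw tentative messages for the corrupt parties from their simulated states, according to the protocol. Let $X$ be the resulting vector of states and messages.
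\IF{round $j$ is quiet}
\STATE Record $x^j=X$. Give up if $\nu_j(x^j)=0$.
\STATE Bring each party $l$ to the state $\Gamma(x^j)_l$.
\ELSE
\STATE Give up if $\nu_j(X_{-A})=0$. Otherwise record $x^j$, where $x^j_{-A}=X_{-A}$ and $x^j_A\sim\nu_j(\cdot\mid X_{-A})$.
\STATE Give up if the pivot is not in $B$.
\STATE Independently for each party $l$, bring it to the state $\Gamma(\bar x^j)_l$ with probability $\lambda_j$, and to $\Gamma(x^j)_l$ otherwise.
\ENDIF
\ENDFOR
\end{algorithmic}
\label{alg:attack}
\end{algorithm}

\par This is a valid $t$-adversary.
It corrupts at most $2s\le t$ parties, all at the start.
Unless it has given up, the vectors $x^j$ and $\bar x^j$ agree with $X$ in all honest coordinates.
So it can bring an honest party to either of the two states by choosing the messages that this party receives from corrupt parties.

\paragraph*{Performance analysis}
Condition on $A$, $B$ and the record $x^1,\ldots,x^{j-1}$, and suppose that the adversary has not given up.
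The real and simulated states were produced from the record by fresh coins, and they have distribution $\pi_{j-1}$.
Hence $X$ has distribution $\mu_j$ in round $j$.
The adversary then records a given point $x^j$ in the support of $\nu_j$ with probability $\nu_j(x^j)/\rho_j$, where
\begin{align}
\rho_j=\begin{cases}
\nu_j(x^j)/\mu_j(x^j)&\text{in a quiet round},\\[2pt]
\nu_j(x^j_{-A})/\mu_j(x^j_{-A})&\text{in a split round}.
\end{cases}
\end{align}
Let $w=(x^1,\ldots,x^r)$ be a possible target sequence, and let $P(w)$ be its set of pivots.
Given $A$ and $B$, the probability that the adversary records $w$ and never gives up is
\begin{align}
\mathbf 1\{P(w)\subseteq B\}\prod_{j=1}^r\frac{\nu_j(x^j)}{\rho_j}. \label{eq:follow}
\end{align}
On this event the final states have distribution $\pi_r$, and the following claim applies.

\begin{claim}\label{claim:end}
If the final states have distribution $\pi_r$, then two honest parties output different bits with probability at least $\psi_r/4$.
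\end{claim}
\begin{IEEEproof}
Let $a$ and $b$ be the probabilities that all honest parties output $1$ and $0$, respectively, and let $d=1-a-b$.
The outputs are independent.
For two fixed honest parties, the first outputs $1$ and the second outputs $0$ with probability at least $ab$.
So $d\ge ab$.
More than $n/2$ parties are honest, so $u=\varphi_r(\pi_r)$ satisfies $u\le a+d$ and $1-u\le b+d$. Therefore
$\psi_r/2\le u(1-u)\le(a+d)(b+d)=ab+d\le2d$.
\end{IEEEproof}

Since $|P(w)|\le r\le s$, every $w$ satisfies
\begin{align}
\Prob_B(P(w)\subseteq B)\ge\frac{\binom sr}{\binom nr}\ge\frac{(s/r)^r}{(en/r)^r}=\left(\frac\epsilon e\right)^r. \label{eq:guess}
\end{align}
Let $\E^*$ denote expectation when $w$ has the target distribution $\prod_j\nu_j(x^j)$ and $A$ is \textit{independent} of $w$.
Define
\begin{align}
Z_j=\rho_j\,\frac{\psi_{j-1}}{\psi_j}>0 .
\end{align}
In a quiet round, \eqref{eq:quiet} gives $Z_j=\psi_{j-1}/\E_{\mu_j}\psi(h)\le2$.
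In a split round, $Z_j=2\psi_{j-1}\rho_j$.
Under $\E^*$ and given $x^1,\ldots,x^{j-1}$, the set $A$ is still uniform and independent of $x^j$.
So Lemma~\ref{lem:boundary} and \eqref{eq:var} bound the conditional mean of $\rho_j$ by $2/(\epsilon\psi_{j-1})$.
The two cases together give
\begin{align}
\E^*Z_j\le4/\epsilon\qquad\text{for all }j. \label{eq:Z}
\end{align}
The variables $Z_j$ all depend on the same set $A$, but we need no control of their joint distribution:
\begin{align}
\Prob(\text{failure})
&\stackrel{(a)}\ge\left(\frac\epsilon e\right)^r\E^*\left(\frac{\psi_r}{4\prod_j\rho_j}\right)\nonumber\\
&\stackrel{(b)}=\frac18\left(\frac\epsilon e\right)^r\E^*\exp\Big(-\sum_j\ln Z_j\Big)\nonumber\\
&\stackrel{(c)}\ge\frac18\left(\frac\epsilon e\right)^r\exp\Big(-\sum_j\ln\E^*Z_j\Big)\nonumber\\
&\stackrel{(d)}\ge\frac18\left(\frac{\epsilon^2}{4e}\right)^r.
\end{align}
Step (a) combines \eqref{eq:follow}, Claim~\ref{claim:end} and \eqref{eq:guess}.
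Step (b) uses $\prod_jZ_j=(\psi_0/\psi_r)\prod_j\rho_j$ and $\psi_0=1/2$.
Step (c) is Jensen's inequality, for the exponential and then for the logarithm, and (d) uses \eqref{eq:Z}.
Finally, $\epsilon\ge t/(3n)$ and $36e<100$, so the last expression is at least \eqref{eq:imp}.
This proves Theorem~\ref{thm:imp}.

\section{Fail-stop faults: a separation}\label{sec:failstop}
The corrupt parties in Algorithm~\ref{alg:attack} choose their coins.
In this section, we show that this ability is needed: against fail-stop faults, the bound of \cite{KY,CMS} is attained up to a constant in the exponent, even with full information.
The protocol is that of Example~\ref{ex:toy}, run by a random committee.
Sums of coins are used against fail-stop faults in \cite{BJBO}, and a many-valued random threshold is used to reduce the failure probability in \cite{FLL,GGL}.

\begin{theorem}[\textbf{Fail-stop faults}]\label{thm:failstop}
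For every integer $1\le r\le n^{2/3}$, there is a protocol with $r+1$ rounds that fails against any fail-stop $t$-adversary with probability at most
\begin{align}
\left(10\,r^{-1/8}\right)^r+2e^{-r^{3/2}/12}. \label{eq:failstop}
\end{align}
\end{theorem}
\begin{IEEEproof}
Write bits as signs, and break all ties in favor of $+1$.
In a preliminary round, each party $i$ sends its input to everybody and sets $b_i$ to the majority of the inputs received.
It also becomes a \textit{member} with probability $m/n$, where $m=r^{3/2}$.
In each of the next $r$ rounds, every member $i$ tosses a fair sign $c_i$ and sends $2b_i+c_i$ to everybody.
Every party then replaces its sign by the sign of the sum received.
The final signs are the outputs.

By the Chernoff bounds, except with probability $e^{-m/3}+e^{-m/12}$, there are at most $2m$ members, of which at least $m/3$ are honest.
Fix such a set of members.
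If all running parties have the same sign, they keep it.
If the honest inputs are equal, all running parties hold this input after the preliminary round, so the execution does not fail.
It remains to bound the probability of disagreement.

Let $\Sigma_j$ be the sum of $2b_i+c_i$ over the members running at the start of the $j$th of the $r$ rounds.
Call the round \textit{close} if $|\Sigma_j|\le12\sqrt r$.
Given the past, $\Sigma_j$ is a constant plus a sum of at least $m/3$ independent fair signs.
Its parity is fixed, and it takes each value with probability at most $\sqrt{3/m}$.
So the round is close with conditional probability at most
\begin{align}
(12\sqrt r+1)\sqrt{3/m}\le23\,r^{-1/4}.
\end{align}
We may assume that the right side is below $1$, since otherwise \eqref{eq:failstop} exceeds $1$.

Each stopped member changes a received sum by at most $3$.
If a round is not close and at most $4\sqrt r$ members are stopped in it, all running parties therefore obtain the same sign.
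Fewer than $2m/(4\sqrt r)=r/2$ rounds can have more stopped members.
So disagreement requires at least $r/2$ close rounds.
This has probability at most $2^r(23\,r^{-1/4})^{r/2}\le(10\,r^{-1/8})^r$.
\end{IEEEproof}

\par The compiler of \cite{GPV} turns a fail-stop protocol into a Byzantine one with a factor $O(\log^*n)$ more rounds, provided that the protocol works with Santha--Vazirani sources in place of fair coins.
For arbitrary randomized protocols, a larger loss is unavoidable if reliability is to be kept.

\begin{corollary}\label{cor:compiler}
Fix constants $c>0$ and $0<\beta<1/3$.
Suppose that a compiler turns every agreement protocol with failure probability at most $\delta$ against $\lceil n/3\rceil-1$ fail-stop faults into one with failure probability at most $\delta^c$ against $\lfloor\beta n\rfloor$ Byzantine faults.
Then, for some protocols, it multiplies the number of rounds by $\Omega(\log n)$.
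\end{corollary}
\begin{IEEEproof}
Apply the compiler to the protocol of Theorem~\ref{thm:failstop} with $r=\lfloor n^{2/3}\rfloor$, and let $\delta$ be the bound \eqref{eq:failstop}.
Then $\log(1/\delta^c)=\Theta(r\log n)$.
By Corollary~\ref{cor:rounds}, the compiled protocol needs $\Omega(\min\{n,r\log n\})=\Omega(r\log n)$ rounds.
\end{IEEEproof}

\begin{thebibliography}{19}

\bibitem{PSL}
M.~Pease, R.~Shostak, and L.~Lamport, ``Reaching agreement in the presence of faults,'' \emph{Journal of the ACM}, vol.~27, no.~2, 1980.

\bibitem{FL}
M.~J. Fischer and N.~A. Lynch, ``A lower bound for the time to assure interactive consistency,'' \emph{Information Processing Letters}, vol.~14, no.~4, 1982.

\bibitem{KY}
A.~R. Karlin and A.~C. Yao, ``Probabilistic lower bounds for Byzantine agreement and clock synchronization,'' manuscript, 1984.

\bibitem{CMS}
B.~Chor, M.~Merritt, and D.~B. Shmoys, ``Simple constant-time consensus protocols in realistic failure models,'' \emph{Journal of the ACM}, vol.~36, no.~3, 1989.

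\bibitem{FM}
P.~Feldman and S.~Micali, ``An optimal probabilistic protocol for synchronous Byzantine agreement,'' \emph{SIAM Journal on Computing}, vol.~26, no.~4, 1997.

\bibitem{FLL}
M.~Fitzi, C.-D. Liu-Zhang, and J.~Loss, ``A new way to achieve round-efficient Byzantine agreement,'' in \emph{ACM Symposium on Principles of Distributed Computing (PODC)}, 2021.

\bibitem{GGL}
D.~Ghinea, V.~Goyal, and C.-D. Liu-Zhang, ``Round-optimal Byzantine agreement,'' in \emph{EUROCRYPT}, 2022.

\bibitem{GKL}
D.~Ghinea, I.~Klasovit\'a, and C.-D. Liu-Zhang, ``Round-optimal Byzantine agreement without trusted setup,'' Cryptology ePrint Archive, Paper 2026/370, 2026.

\bibitem{BJBO}
Z.~Bar-Joseph and M.~Ben-Or, ``A tight lower bound for randomized synchronous consensus,'' in \emph{ACM Symposium on Principles of Distributed Computing (PODC)}, 1998.

\bibitem{DP}
F.~Dufoulon and G.~Pandurangan, ``Improved Byzantine agreement under an adaptive adversary,'' arXiv:2506.04919, 2025.

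\bibitem{Efron}
Y.~Efron, ``Settling the round complexity of Byzantine agreement against a full-information, adaptive adversary,'' arXiv:2607.14413, 2026.

\bibitem{BPV}
M.~Ben-Or, E.~Pavlov, and V.~Vaikuntanathan, ``Byzantine agreement in the full-information model in $O(\log n)$ rounds,'' in \emph{ACM Symposium on Theory of Computing (STOC)}, 2006.

\bibitem{GPV}
S.~Goldwasser, E.~Pavlov, and V.~Vaikuntanathan, ``Fault-tolerant distributed computing in full-information networks,'' in \emph{IEEE Symposium on Foundations of Computer Science (FOCS)}, 2006.

\bibitem{CHMOS}
R.~Cohen, I.~Haitner, N.~Makriyannis, M.~Orland, and A.~Samorodnitsky, ``On the round complexity of randomized Byzantine agreement,'' in \emph{International Symposium on Distributed Computing (DISC)}, 2019. Full version: arXiv:1907.11329.

\bibitem{ACH}
H.~Attiya and K.~Censor-Hillel, ``Lower bounds for randomized consensus under a weak adversary,'' \emph{SIAM Journal on Computing}, vol.~39, no.~8, 2010.

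\bibitem{RZ}
A.~Russell and D.~Zuckerman, ``Perfect information leader election in $\log^*n+O(1)$ rounds,'' \emph{Journal of Computer and System Sciences}, vol.~63, no.~4, 2001.

\bibitem{BGP}
P.~Berman, J.~A. Garay, and K.~J. Perry, ``Towards optimal distributed consensus,'' in \emph{IEEE Symposium on Foundations of Computer Science (FOCS)}, 1989.

\bibitem{Dolev}
D.~Dolev, ``The Byzantine generals strike again,'' \emph{Journal of Algorithms}, vol.~3, no.~1, 1982.

\bibitem{OD}
R.~O'Donnell, \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\end{thebibliography}

\appendix

\subsection{Proof of Lemma~\ref{lem:king}}\label{app:king}
Each party holds a bit, which it returns at the end.
There is one phase for each entry of $K$, and that party is the \textit{king} of the phase.
A phase has three rounds:
\begin{enumerate}
\item Every party sends its bit to all parties.
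\item A party that received the same bit at least $n-t$ times proposes it to all parties. A party that receives at least $t+1$ proposals for a bit adopts it. It is \textit{firm} in this phase if it receives at least $n-t$ such proposals.
\item The king sends its bit to all parties. Every party that is not firm adopts this bit, or $0$ if no bit arrives.
\end{enumerate}
If all honest parties enter a phase with the same bit, they all propose it, become firm and keep it.
This proves (i).

\par Two sets of $n-t$ parties share an honest party, so all honest proposals in a phase are for the same bit.
Only this bit can be adopted in the second round.
Suppose that the king is honest.
If some honest party is firm, then at least $n-2t\ge t+1$ honest parties proposed its bit.
All honest parties, including the king, then adopt this bit in the second round and still hold it after the third.
If no honest party is firm, they all adopt the king's bit.
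In both cases they leave the phase with the same bit, and they keep it in later phases.
This proves (ii).

\subsection{Proof of Lemma~\ref{lem:design}}\label{app:design}
Choose the lists independently and uniformly from $[n]^k$.
It suffices to consider sets $S$ of size exactly $t$.
The number $Y$ of lists inside such a set is binomial with parameters $N$ and $1/M$.
Hence $\E\,2^Y=(1+1/M)^N\le e^{n+1}$.
By Markov's inequality and a union bound over $S$, property (i) fails with probability at most $2^ne^{n+1}2^{-4n}<1$.

\par Since $k\le t$, we have $n<M\le(n/t)^t\le e^{n/e}<2^n$.
So $p_0=(n/M)^{1/n}$ lies between $1/2$ and $1$.
Let $p=\lceil2np_0\rceil/(2n)$.
Then $p\le1$ and $p_0\le p\le(1+1/n)p_0$, which gives
\begin{align}
n/M\le p^n\le en/M.
\end{align}
Choose the sets $W_{\ell,i}$ independently and uniformly among the subsets of $[2n]$ of size $2np$.
A fixed $a\in[2n]^n$ has no suitable $\ell$ with probability $(1-p^n)^N\le e^{-n^2}$.
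So property (ii) fails with probability at most $(2n)^ne^{-n^2}<1$.
Property (i) concerns only the lists and property (ii) only the sets, so both can be satisfied together.

\end{document}
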